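\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\bary}{\operatorname{bar}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\arsinh}{\operatorname{arsinh}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{Proper actions on $\SO(n,1)$ and geodesic foliations}
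\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study discrete subgroups of $G\times G$ acting properly on $G=\SO_0(n,1)$ by left and right multiplication. In the geometrically finite case, Gu\'eritaud and Kassel proved that properness amounts to the existence of an equivariant contraction of $\HH^n$, and they asked whether this holds for all finitely generated groups. We show that it does not: for every $n\geq3$, a closed surface group acts properly although its best Lipschitz constant is $1$. We then give a criterion which needs no finiteness assumption: a torsion-free discrete group acts properly if and only if it preserves a foliation of $G$ by translates of $\SO(n)$. In particular, every quotient of $\PSL(2,\R)$ by such a group is fibered by timelike geodesics, and the quotients of $\PSL(2,\C)$ by finitely generated ones are tame.
\end{abstract}

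\maketitle
\tableofcontents

\section{Introduction}

Let $G=\SO_0(n,1)$, $n\geq2$, be the group of orientation-preserving isometries of the hyperbolic space $X=\HH^n$, and let $K\cong\SO(n)$ be the stabilizer of a point $o$. The group $G\times G$ acts on $G$ by $(g_1,g_2)\cdot g=g_1gg_2^{-1}$, preserving the Killing metric. The quotients of $G$ by discrete subgroups acting freely and properly are anti-de Sitter $3$-manifolds when $n=2$, and holomorphic Riemannian $3$-manifolds of constant curvature when $n=3$. Up to switching the factors, a torsion-free discrete subgroup acting properly is a graph
\[
\Gamma_\rho=\{(\gamma,\rho(\gamma)) : \gamma\in\Gamma\},
\]
where $\Gamma\subset G$ is discrete and $\rho:\Gamma\to G$ is a homomorphism \cite{KR,Kassel}. The problem is to decide which graphs occur.

\subsubsection{Definition}
Denote by $\lambda(g)$ the translation length of $g\in G$. We call $\rho$ \textbf{admissible} if $\Gamma_\rho$ acts properly on $G$ and $\lambda(\rho(\gamma))<\lambda(\gamma)$ for some $\gamma$; the second condition only fixes the order of the factors. A map $f:X\to X$ is \textbf{equivariant} if $f(\gamma x)=\rho(\gamma)f(x)$ for all $\gamma$ and $x$. Set
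\[
C(\rho)=\inf_{f\text{ equivariant}}\Lip(f),\qquad
C'(\rho)=\sup_{\lambda(\gamma)>0}\frac{\lambda(\rho(\gamma))}{\lambda(\gamma)}\leq C(\rho).
\]

\medskip

Gu\'eritaud and Kassel proved that, for geometrically finite $\Gamma$, the representation $\rho$ is admissible if and only if $C(\rho)<1$. Outside of a degenerate case involving cusps, this is also equivalent to $C'(\rho)<1$ \cite[Thm.~1.8]{GK}. They showed that the criterion fails for infinitely generated groups, and left open the remaining case.

\begin{question}[{\cite[\S1.4 and App.~C]{GK}}]\label{question}
Does this criterion hold when $\Gamma$ is finitely generated and geometrically infinite?
\end{question}

\subsection{Properness vs uniform contraction}
Such groups exist only for $n\geq3$. The answer is negative in each of these dimensions.

\begin{theorem}\label{thmA}
Let $n\geq3$. There exist a discrete subgroup $\Gamma\subset G$ without parabolic elements, isomorphic to the fundamental group of a closed surface of genus two, a number $\theta\notin\pi\mathbb{Q}$, and a continuous family $(\rho_\alpha)_{\alpha\in\R}$ of representations of $\Gamma$ by translations along a fixed geodesic, such that
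\begin{enumerate}
\item $C(\rho_\alpha)=C'(\rho_\alpha)=1$ for every $\alpha$;
\item $\rho_\alpha$ is admissible if and only if $\alpha\notin\theta\Z+\pi\Z$.
\end{enumerate}
\end{theorem}

The group $\Gamma$ is the fiber group of a hyperbolic mapping torus, and $e^{i\theta}$ is an eigenvalue of the monodromy on homology. The manifold $\Gamma\backslash\HH^3$ contains a sequence of closed geodesics, indexed by $j\in\Z$, whose lengths are multiplied by $|\cos(j\theta-\alpha)|$ under $\rho_\alpha$. Everything else is contracted uniformly.

\subsection{Geodesic foliations vs distance-decreasing maps}
To find the correct criterion, and to see why these actions are proper, we look at foliations. For $x,y\in X$ put
\[
L(x,y)=\{g\in G : gy=x\}.
\]
These are the translates of $K$ under $G\times G$. They are totally geodesic, and for $n=2$ they are the timelike geodesics of $\PSL(2,\R)$. By a \textbf{geodesic foliation} of $G$ we mean a partition into sets $L(x,y)$ such that the pair $(x,y)$ attached to the leaf through $g$ depends continuously on $g$.

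A map $f$ is \textbf{distance-decreasing} if $d(f(x),f(x'))<d(x,x')$ whenever $x\neq x'$. Allout, Boukholkhal, Messaci and Zeghib \cite{ABMZ}, adapting an argument of Gluck and Warner \cite{GW}, showed that a component of the timelike part of a geodesic foliation of anti-de Sitter $3$-space is the graph of such a map. They also observed that the leaves fill the whole space when $f$ is a contraction, but not always. The exact condition lies between these two properties. Say that $f$ is \textbf{lagging} if
\[
D_f(x):=d(o,x)-d(f(o),f(x))\longrightarrow+\infty\qquad\text{as }x\to\infty .
\]
This does not depend on the base point, and is preserved when $f$ is replaced by a map at bounded distance from it.

\begin{theorem}\label{thmB}
Up to switching the factors, the geodesic foliations of $G$ are exactly the families $(L(x,f(x)))_{x\in X}$, where $f:X\to X$ is distance-decreasing and lagging.
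\end{theorem}

\subsection{Arbitrary discrete groups}
Invariant foliations turn out to characterize properness, for finitely and infinitely generated groups alike.

\begin{theorem}\label{thmC}
For a torsion-free discrete subgroup $\Delta\subset G\times G$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\Delta$ acts properly on $G$;
\item[(ii)] $\Delta$ preserves a geodesic foliation of $G$;
\item[(iii)] up to switching the factors, $\Delta=\Gamma_\rho$ with $\Gamma$ discrete, and there is a smooth lagging equivariant map $f:X\to X$ with $\|d_xf\|<1$ for all $x$.
\end{enumerate}
In this case $\Delta\backslash G$ is a smooth fiber bundle over the hyperbolic manifold $\Gamma\backslash X$, whose fibers are images of translates of $K$.
\end{theorem}

So the uniform bound of \cite{GK} is lost beyond geometric finiteness, while its geometric consequence survives.

\begin{corollary}\label{corD}
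Let $\Delta$ be a torsion-free discrete subgroup of $G\times G$ acting properly.
\begin{enumerate}
\item If $n=2$, then $\Delta\backslash G$ is a circle bundle over a hyperbolic surface, with timelike geodesic fibers. The bundle is trivial if $\Delta\backslash G$ is not compact.
\item If $n=3$ and $\Delta$ is finitely generated, then $\Delta\backslash G$ is the interior of a compact manifold with (possibly empty) boundary.
\end{enumerate}
\end{corollary}

\subsection{AI declaration}
The arguments and the text of this paper were produced by an AI system.

\section{Further comments and results}

\subsection{The geometrically finite case}
Salein \cite{Salein} noticed that an equivariant contraction makes the action proper. The converse is due to Kassel \cite{KasselThesis} for convex cocompact surfaces, and to Gu\'eritaud and Kassel \cite{GK} for geometrically finite groups in all dimensions. The fibration defined by a contraction appears in \cite{DGK,GK}. Thus Theorem \ref{thmC} is known when $\Gamma$ is geometrically finite. The proof in \cite{GK} produces a maximally stretched lamination in a compact part of the convex core. In the admissible examples of Theorem \ref{thmA} no such lamination exists, and the proof of Theorem \ref{thmC} has to avoid compactness in $\Gamma\backslash X$ altogether.

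\subsection{Sharpness and deformations}
In the terminology of Kassel and Kobayashi \cite{KK}, an admissible $\rho$ gives a \emph{sharp} action if $d(o,\rho(\gamma)o)\leq k\,d(o,\gamma o)+k'$ for some $k<1$, some $k'$ and all $\gamma$. This forces $C'(\rho)\leq k$. Kassel and Tholozan \cite{KT} proved that proper cocompact actions on reductive homogeneous spaces are sharp. On $G$, the non-sharp examples of \cite[\S10]{GK} are infinitely generated. Theorem \ref{thmA} gives a proper non-sharp action of a surface group on $\PSL(2,\C)$. It also gives a curve of representations along which proper and non-proper actions are both dense.

\subsection{Fibrations of other quotients}
Tholozan \cite[\S8]{Tholozan} conjectured that compact quotients of reductive homogeneous spaces fiber by translates of a maximal compact subspace; see \cite[\S1.6]{KMT}. For the space $G$, Theorem \ref{thmC} shows that the compactness hypothesis can be dropped. Our proof uses constant curvature in an essential way (Lemma \ref{hinge}), and we make no claim about the other groups of rank one.

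\subsection{Equivariant extension of Lipschitz maps}
The main tool is an equivariant form of the Kirszbraun--Valentine theorem \cite{Valentine}, valid for every torsion-free discrete group (Corollary \ref{kirszbraun}). For geometrically finite groups this is \cite[Thm.~1.6]{GK}. Minimizing the worst stretch and comparing angles is the classical method, and averaging several extensions by barycenters is borrowed from \cite{GK}. We close the argument by looking at the \emph{farthest} point at which the worst stretch is attained. We also apply the extension theorem in $\HH^{n+1}$, where an additive error in the Lipschitz inequality can be absorbed.

\section{Geodesic foliations of \texorpdfstring{$\SO_0(n,1)$}{SO(n,1)}}

Let $a_x\in G$ be the transvection taking $o$ to $x$; it depends smoothly on $x$. Then $L(x,y)=a_xKa_y^{-1}$ is a compact submanifold of codimension $n$. It determines the pair $(x,y)$, since $o$ is the only fixed point of $K$. Moreover
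\[
(g_1,g_2)\cdot L(x,y)=L(g_1x,g_2y).
\]
Switching the two factors corresponds to the inversion of $G$.

\subsection{The intersection lemma}

\begin{lemma}\label{intersection}
The sets $L(x,y)$ and $L(x',y')$ meet if and only if $d(x,x')=d(y,y')$.
\end{lemma}

\begin{proof}
A common point is an element of $G$ taking $(y,y')$ to $(x,x')$, and $G$ is transitive on pairs of points at a given distance.
\end{proof}

\subsection{Global foliations}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $f$ be distance-decreasing and lagging, and let $g\in G$. We have $g\in L(x,f(x))$ exactly when $x$ is a fixed point of $g\circ f$. Now
\begin{equation}\label{inward}
d(o,gf(x))\leq d(o,gf(o))+d(o,x)-D_f(x).
\end{equation}
Hence $g\circ f$ maps every large enough closed ball centered at $o$ into itself. It has a fixed point $\Pi(g)$ by Brouwer's theorem, and only one since it is distance-decreasing. By \eqref{inward}, $D_f(\Pi(g))\leq d(o,gf(o))$, so $\Pi$ is locally bounded. Its graph is closed, so it is continuous. Thus $f$ defines a geodesic foliation.

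Conversely, consider a geodesic foliation. Let $\tau:G\to X\times X$ be the map giving the leaf through a point, and $S=\tau(G)$. We use the sign argument of \cite{GW,ABMZ}. By Lemma \ref{intersection}, the function
\[
e\bigl((x,y),(x',y')\bigr)=d(x,x')-d(y,y')
\]
does not vanish on pairs of distinct points of $S$. For $s\in S$, the set $S\setminus\{s\}$ is connected, being the image of the complement of a submanifold of codimension $n\geq2$. So $e(s,\cdot)$ has constant sign on it. As $e$ is symmetric, this sign is independent of $s$, and after switching the factors it is positive. Therefore $S$ is the graph of a distance-decreasing map $f:V\to X$, with $V\subset X$.

The map $G\to X\times K$, $g\mapsto(x,a_x^{-1}ga_y)$, where $(x,y)=\tau(g)$, is continuous and injective, with image $V\times K$. By invariance of domain, $V$ is open. If $x_i\in V$ converges to $x$, then $f(x_i)$ converges to some $y$, and $\tau(a_xa_y^{-1})=\lim\tau(a_{x_i}a_{f(x_i)}^{-1})=(x,y)$. So $V$ is closed, and $V=X$.

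It remains to see that $f$ is lagging. We argue as in Julia's lemma. Suppose that $D_f(x_i)\leq k$ for a sequence $x_i\to\xi\in\partial X$. Passing to a subsequence, $f(x_i)\to\eta\in\partial X$. Let $b_\xi$ and $b_\eta$ be the Busemann functions vanishing at $o$ and $f(o)$ respectively. For every $x$,
\[
b_\eta(f(x))=\lim\bigl(d(f(x),f(x_i))-d(f(o),f(x_i))\bigr)\leq b_\xi(x)+k .
\]
The group $G$ is transitive on horospheres, so there is $g\in G$ with $b_\xi\circ g=b_\eta-k-1$. Then $b_\xi(gf(x))\leq b_\xi(x)-1$ for all $x$. So $g\circ f$ has no fixed point and $g$ lies on no leaf, a contradiction.
\end{proof}

\subsection{Invariant foliations}

\begin{proposition}\label{easy}
In Theorem \ref{thmC}, condition {\rm(iii)} implies {\rm(ii)} and the last assertion, and {\rm(ii)} implies {\rm(i)}.
\end{proposition}

\begin{proof}
Assume (ii). Up to switching the factors, the foliation is given by a map $f$ as in Theorem \ref{thmB}. Its invariance means that $f(g_1x)=g_2f(x)$ for all $(g_1,g_2)\in\Delta$. If $g_1$ stays in a compact set, then so does $g_2$. As $\Delta$ is discrete, it acts properly on $X$ through the first factor. The map $\Pi:G\to X$ is continuous and satisfies $\Pi(g_1gg_2^{-1})=g_1\Pi(g)$, so $\Delta$ acts properly on $G$.

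Assume (iii). Then $f$ is distance-decreasing and lagging, and it defines an invariant foliation. Since $\|df\|<1$, the map $\Pi$ is smooth by the implicit function theorem. Hence $(x,k)\mapsto a_xka_{f(x)}^{-1}$ is a diffeomorphism $X\times K\to G$, which identifies $\Pi$ with the first projection. As $\Gamma$ acts freely and properly on $X$, the map $\Pi$ descends to a smooth bundle $\Delta\backslash G\to\Gamma\backslash X$.
\end{proof}

\section{Extension of equivariant maps}

In this section $\Gamma\subset G$ is any torsion-free discrete subgroup and $\rho:\Gamma\to G$ is any homomorphism. We view $X$ as a hyperplane of $Z=\HH^{n+1}$ and let $G$ act on $Z$, preserving each side of $X$. The action of $\Gamma$ on $Z$ is free and proper. A map defined on a subset of $Z$ is called lagging if it satisfies the same condition as before, with a base point in this subset.

\subsection{Comparison of angles}

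\begin{lemma}\label{hinge}
Let $q\geq1$. Let $z,b_1,b_2\in Z$ and $y,p_1,p_2\in X$ satisfy $d(y,p_i)=q\,d(z,b_i)>0$. If $\angle_y(p_1,p_2)\geq\angle_z(b_1,b_2)$, then $d(p_1,p_2)\geq q\,d(b_1,b_2)$. If the first inequality is strict, so is the second.
\end{lemma}

\begin{proof}
Each triple lies in a hyperbolic plane. In polar coordinates, the map $(r,\vartheta)\mapsto(r/q,\vartheta)$ of $\HH^2$ is $1/q$-Lipschitz, because $\sinh(r/q)\leq(\sinh r)/q$. This settles the case of equal angles. Finally, the third side of a triangle increases strictly with the opposite angle.
\end{proof}

\subsection{Adding one orbit}

\begin{proposition}\label{orbit}
Let $A\subset Z$ be non-empty, closed and $\Gamma$-invariant, let $\varphi:A\to X$ be equivariant and $1$-Lipschitz, and let $z\in Z\setminus A$.
\begin{enumerate}
\item The map $\varphi$ has a $1$-Lipschitz equivariant extension to $A\cup\Gamma z$.
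\item If $\varphi$ is distance-decreasing and lagging, then there are $y\in X$ and $\varepsilon>0$ such that, for all $a\in A$ and all $\gamma\neq1$,
\[
d(y,\varphi(a))\leq d(z,a)-\varepsilon,\qquad d(y,\rho(\gamma)y)\leq d(z,\gamma z)-\varepsilon .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $y\in X$, extend $\varphi$ to a map $F_y$ by setting $F_y(\gamma z)=\rho(\gamma)y$. The set $B=(A\cup\Gamma z)\setminus\{z\}$ is closed and lies at positive distance from $z$. For $b\in B$ put $\ell_b(y)=d(y,F_y(b))$, a $2$-Lipschitz function of $y$, and consider
\[
P(y)=\sup_{b\in B}\frac{\ell_b(y)}{d(z,b)},\qquad Q(y)=\sup_{b\in B}\bigl(\ell_b(y)-d(z,b)\bigr).
\]
Fix $a_0\in A$. Comparing $\gamma z$ with $\gamma a_0$, we see that $\ell_b(y)-d(z,b)$ is bounded above on $B$, and that it tends to $-\infty$ as $b\to\infty$ if $\varphi$ is lagging. Both statements are locally uniform in $y$. So $P$ and $Q$ are finite and continuous. The term $b=a_0$ shows that they tend to $+\infty$ with $y$, so they attain their minima. By equivariance, $F_y$ is $\max(1,P(y))$-Lipschitz.

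Statement (1) says that $\min P\leq1$. It implies $\min Q\leq0$, and (2) says that $\min Q<0$. We prove both by contradiction, with the same argument. For (1), let $y$ minimize $P$ and suppose that $q:=P(y)>1$. For (2), let $y$ minimize $Q$, suppose that $Q(y)=0$, and put $q=1$. In both cases $F=F_y$ is $q$-Lipschitz, and the set
\[
T=\{b\in B : \ell_b(y)=q\,d(z,b)\}
\]
is non-empty and compact. Outside any neighborhood of $T$, the terms of the supremum under consideration stay below it by a definite amount. Note that $\gamma z\in T$ implies $\gamma^{-1}z\in T$. For $b\in T$, let $v_b$ be the unit vector at $z$ pointing to $b$, and $u_b$ the unit vector at $y$ pointing to $F(b)$.

The convex hull of the $u_b$ contains $0$. Otherwise there is a vector $w$ with $\ip{w}{u_b}>0$ for all $b\in T$. The derivative of $\ell_b$ in the direction $w$ is $-\ip{w}{u_b}$ if $b\in A$, and $-\ip{w}{u_{\gamma z}}-\ip{w}{u_{\gamma^{-1}z}}$ if $b=\gamma z$. It is negative on $T$, hence uniformly negative for $b$ near $T$ and at points near $y$. Moving $y$ slightly in the direction $w$ would then lower the supremum.

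So $\sum t_iu_{b_i}=0$ for finitely many $b_i\in T$ and some $t_i>0$. Since $F$ is $q$-Lipschitz, Lemma \ref{hinge} gives
\begin{equation}\label{gram}
\ip{u_b}{u_{b'}}\geq\ip{v_b}{v_{b'}}\qquad\text{for all }b,b'\in T .
\end{equation}
Thus $\|\sum t_iv_{b_i}\|^2\leq\|\sum t_iu_{b_i}\|^2$, and $\sum t_iv_{b_i}=0$ as well.

Now let $b$ be a point of $T$ farthest from $z$. The sums $\sum t_i\ip{u_b}{u_{b_i}}$ and $\sum t_i\ip{v_b}{v_{b_i}}$ both vanish. So \eqref{gram} is an equality for each pair $(b,b_i)$, and $\ip{v_b}{v_{b'}}\leq0$ for some $b'=b_i$. The equality of angles, Lemma \ref{hinge} and the Lipschitz bound give
\[
d(F(b),F(b'))=q\,d(b,b').
\]
The angle at $z$ being at least $\pi/2$, we also have $d(b,b')>d(z,b)$. Suppose that one of $b,b'$ is of the form $\gamma z$. Applying $\gamma^{-1}$ to the other one gives a point of $T$ at distance $d(b,b')$ from $z$, against the choice of $b$. So $b$ and $b'$ are distinct points of $A$, and $\varphi$ multiplies their distance by $q$. This is impossible in both cases.
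\end{proof}

\begin{corollary}\label{kirszbraun}
Every equivariant $1$-Lipschitz map from a non-empty closed invariant subset of $Z$ to $X$ has an equivariant $1$-Lipschitz extension to $Z$.
\end{corollary}

\begin{proof}
Add the orbits of a dense sequence one after the other, using Proposition \ref{orbit}(1), and extend by continuity.
\end{proof}

\section{From proper actions to foliations}

We now prove that (i) implies (iii) in Theorem \ref{thmC}. The starting point is the following result, which requires no finiteness assumption.

\begin{fact}[Kassel {\cite[Thm.~1.3]{Kassel}}]\label{kassel}
Let $\Delta\subset G\times G$ be a torsion-free discrete subgroup acting properly on $G$. Up to switching the factors, $\Delta=\Gamma_\rho$ with $\Gamma$ discrete, and the function
\[
\delta(\gamma)=d(o,\gamma o)-d(o,\rho(\gamma)o)
\]
tends to $+\infty$ outside the finite subsets of $\Gamma$.
\end{fact}

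We fix such a pair $(\Gamma,\rho)$ throughout the section.

A probability measure $\nu$ with bounded support in $X$ has a barycenter $\bary(\nu)$, the minimum point of $y\mapsto\int d(y,\cdot)^2d\nu$. It is natural under isometries and lies in every closed ball containing the support. Moreover,
\begin{equation}\label{coupling}
d(\bary(\nu),\bary(\nu'))\leq\int d(y,y')\,d\pi(y,y')
\end{equation}
for every coupling $\pi$ of $\nu$ and $\nu'$ \cite[\S6]{Sturm}. We also fix a smooth radial probability density supported in the open unit ball of $\R^n$, and we denote by $\nu_{x,r}$ its image under $v\mapsto\exp_x(rv)$.

\subsection{A coarse solution}

\begin{proposition}\label{coarse}
There is a continuous lagging equivariant map $c:X\to X$ such that $d(c(x),c(x'))\leq d(x,x')+\log4$ for all $x,x'$.
\end{proposition}

\begin{proof}
For $x,y\in X$ set
\[
M_x(y)=\sup_{\gamma\in\Gamma}\bigl(d(y,\rho(\gamma)o)-d(x,\gamma o)\bigr).
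\]
The term of index $\gamma$ is at most $d(y,o)+d(x,o)-\delta(\gamma)$, so the supremum is locally a maximum of finitely many terms. We have
\[
M_{\gamma x}(\rho(\gamma)y)=M_x(y),\qquad |M_x-M_{x'}|\leq d(x,x'),\qquad M_x(y)\geq d(y,o)-d(x,o).
\]
Let $m(x)$ be the minimum of $M_x$, attained at a point $c$. Call $\gamma$ \emph{active} if its term equals $m(x)$ at $c$.

For every $y\neq c$, there is an active $\gamma$ such that $p=\rho(\gamma)o$ satisfies $p=c$ or $\angle_c(y,p)\geq\pi/2$. Indeed, otherwise moving $c$ toward $y$ would lower all the active terms. By the law of cosines, $\cosh d(y,p)\geq\cosh d(y,c)\cosh d(c,p)$. Hence $d(y,p)>d(c,p)$ and
\begin{equation}\label{obtuse}
d(y,p)\geq d(y,c)+d(c,p)-\log4 .
\end{equation}
The first inequality shows that the minimum point $c=c(x)$ is unique, so it depends continuously and equivariantly on $x$. The second gives $M_x(y)\geq m(x)+d(y,c(x))-\log4$ for all $y$. Therefore
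\[
m(x')+d(c(x),c(x'))-\log4\leq M_{x'}(c(x))\leq m(x)+d(x,x').
\]
Exchanging $x$ and $x'$ and adding, we get the required inequality.

Next, we claim that $m(x)\to-\infty$ as $d(x,\Gamma o)\to\infty$. Take an active $\gamma'$ and apply \eqref{obtuse} to $y=\rho(\gamma')o$ (if $y=c$, the inequality holds with $\gamma=\gamma'$). Putting $\beta=\gamma^{-1}\gamma'$, we obtain
\[
2m(x)\leq\log4+d(o,\rho(\beta)o)-d(x,\gamma o)-d(x,\gamma'o).
\]
The right-hand side is at most $\log4-\delta(\beta)$, and also at most $\log4+d(o,\rho(\beta)o)-2d(x,\Gamma o)$. Given $k$, use the second bound for the finitely many $\beta$ with $\delta(\beta)\leq k$, and the first for the others. This gives $2m(x)\leq\log4-k$ as soon as $d(x,\Gamma o)$ is large, which proves the claim.

Finally, let $x_i\to\infty$. If $d(x_i,\Gamma o)\to\infty$, then $D_c(x_i)\to\infty$, because $d(o,c(x))\leq d(o,x)+m(x)$. If $x_i$ stays at bounded distance from points $\gamma_io$, then $D_c(x_i)=\delta(\gamma_i)+O(1)\to\infty$. Every sequence has a subsequence of one of these two kinds, so $c$ is lagging.
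\end{proof}

Put $c_1(x)=\bary(c_*\nu_{x,1})$. This map is equivariant and lies within $1+\log4$ of $c$, so it is lagging. When $d(x,x')\leq1$, the measures $\nu_{x,1}$ and $\nu_{x',1}$ differ by $O(d(x,x'))$ in total variation, and $c$ sends the union of their supports to a set of diameter at most $3+\log4$. By \eqref{coupling}, $c_1$ is Lipschitz. Thus there are constants $k_1,k_2$ with
\begin{equation}\label{twobounds}
d(c_1(x),c_1(x'))\leq\min\bigl(k_1\,d(x,x'),\ d(x,x')+k_2\bigr).
\end{equation}

\subsection{Going up one dimension}

\begin{proposition}\label{local}
There is a lagging equivariant $1$-Lipschitz map $f_0:X\to X$ such that every point has a neighborhood on which $\Lip(f_0)<1$.
\end{proposition}

\begin{proof}
For $h>0$ and $x\in X$, let $\hat x\in Z$ be the point at distance $h$ from $X$, on a fixed side, which projects to $x$. These points form a closed invariant hypersurface $A$. We have $d(\hat x,\hat x')=\psi(d(x,x'))$, where
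\[
\psi(t)=2\arsinh\bigl(\cosh h\,\sinh(t/2)\bigr).
\]
The function $\psi$ is concave on $[0,\infty)$, with $\psi(0)=0$ and $\psi'\geq1$. Choose $h$ so large that $\psi(1)>\max(k_1,1+k_2)$. Then $\psi(t)>k_1t$ for $0<t\leq1$, and $\psi(t)>t+k_2$ for $t\geq1$. By \eqref{twobounds}, the equivariant map
\[
\varphi:A\to X,\qquad \varphi(\hat x)=c_1(x),
\]
is distance-decreasing. It is lagging, since $c_1$ is and $\psi(t)\geq t$.

Let $z\in X$, and take $y$ and $\varepsilon$ as in Proposition \ref{orbit}(2). The closed balls of $Z$ of radius $\varepsilon/3$ around the points $\gamma z$ are disjoint from each other and from $A$. Extend $\varphi$ by the constant $\rho(\gamma)y$ on the ball around $\gamma z$. The inequalities of that proposition show that the result is still $1$-Lipschitz. Extend it to $Z$ by Corollary \ref{kirszbraun}, and restrict to $X$. We obtain an equivariant $1$-Lipschitz map $f_z:X\to X$ which is constant on an open neighborhood $U_z$ of $z$. Since $d(x,\hat x)=h$, it lies within $h$ of $c_1$.

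Choose points $z_1,z_2,\dots$ such that the $U_{z_i}$ cover $X$. Let $f_0(x)$ be the barycenter of the points $f_{z_i}(x)$, with weights $2^{-i}$. The map $f_0$ is equivariant and lies within $h$ of $c_1$, so it is lagging. By \eqref{coupling}, it is $1$-Lipschitz on $X$ and $(1-2^{-i})$-Lipschitz on $U_{z_i}$.
\end{proof}

\subsection{Smoothing}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Proposition \ref{easy}, it remains to make $f_0$ smooth. We use a convolution of variable radius, in the manner of Greene and Wu \cite{GreeneWu}. Let $\kappa(x)$ be the largest $t\leq1/2$ such that $f_0$ is $(1-t)$-Lipschitz on the open ball $B(x,t)$. The function $\kappa$ is positive, $\Gamma$-invariant and $1$-Lipschitz. There is a smooth invariant function $r>0$ with
\[
r<\kappa/2,\qquad \cosh r+\|dr\|\leq1+\kappa :
\]
take a combination, with small enough positive coefficients, of the functions of a locally finite partition of unity on $\Gamma\backslash X$. Set
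\[
f(x)=\bary\bigl((f_0)_*\nu_{x,r(x)}\bigr).
\]
This map is equivariant and lies within $1$ of $f_0$, so it is lagging. The density of $\nu_{x,r(x)}$ is smooth in both variables, and the barycenter is a non-degenerate minimum. So $f$ is smooth, by the implicit function theorem.

Let $x_t$ be a unit speed geodesic and $v_t$ a parallel field along it, of norm at most $1$. By the Jacobi equation, the curve $t\mapsto\exp_{x_t}(r(x_t)v_t)$ has speed at most $\cosh r+\|dr\|$. These curves couple the measures $\nu_{x_t,r(x_t)}$, and \eqref{coupling} yields
\[
\|d_xf\|\leq(1-\kappa(x))(1+\kappa(x))<1. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
For $n=2$, the transition maps of the bundle are left and right translations of $K=\SO(2)$, so the circle bundle is oriented. Such a bundle over an open surface is trivial. For $n=3$, the base is a hyperbolic $3$-manifold with finitely generated fundamental group. By the tameness theorem \cite{Agol,CG}, it is the interior of a compact manifold. The bundle extends over this manifold, and its fiber is compact.
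\end{proof}

\section{A geometrically infinite example}

We now prove Theorem \ref{thmA}. Until the last subsection we work in $\HH^3$.

\subsection{The monodromy}
Let $\Sigma$ be a closed oriented surface of genus two, $\Gamma=\pi_1(\Sigma)$, and $a_1,a_2,b_1,b_2$ a standard symplectic basis of $H_1(\Sigma,\Z)$. Let $a$ be a simple closed curve in the class $a_1$. Let $T$ be the Dehn twist about $a$ which sends $b_1$ to $b_1+a_1$ and fixes $a_1,a_2,b_2$. The formulas
\[
a_1\mapsto-b_1,\qquad a_2\mapsto-b_2,\qquad b_1\mapsto a_1+b_2,\qquad b_2\mapsto a_2+b_1
\]
define a symplectic automorphism. Like every such automorphism, it is induced by a pseudo-Anosov mapping class $\phi$ \cite{Papadopoulos}. We choose a representative fixing a base point outside the support of $T$, and we set $\phi_k=\phi\circ T^k$. On homology, $\phi_k$ is given by the same formulas as $\phi$, except that $\phi_k(b_1)=a_1+b_2-kb_1$.

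For $k\geq2$, let $s\in(0,1/k)$ be the positive root of $s^2+ks-1=0$, and let $\zeta=e^{i\theta}$ satisfy $\zeta+\zeta^{-1}=s$. The number $s$ is irrational, and its Galois conjugate $-1/s$ is less than $-2$. So $\zeta$ is not a root of unity, that is, $\theta\notin\pi\mathbb{Q}$. Define a homomorphism $w:\Gamma\to\C$ by
\[
w(a_1)=1,\qquad w(a_2)=1/s,\qquad w(b_1)=-\zeta,\qquad w(b_2)=-\zeta/s .
\]
Using $1/s=k+s$, one checks on the basis that
\begin{equation}\label{eigen}
w\circ\phi_k=\zeta\,w ,
\end{equation}
and that the four values above have modulus at most $k+1$.

\subsection{A short geodesic}
Let $M_k$ be the mapping torus of $\phi_k$. Its fundamental group is $\Lambda_k=\Gamma\rtimes\langle t\rangle$, with $t\gamma t^{-1}=\phi_k(\gamma)$. Let $N$ be the complement in $M_0$ of the curve $a$, placed in one fiber. Then $M_k$ is a Dehn filling of $N$. The core of the filling solid torus is $a$, and the meridian of $a$ in $M_0$ is homotopic in this solid torus to $a^{\pm k}$. As $\Sigma\setminus a$ is connected, $\pi_1(N)$ is generated by $\Gamma$ and $t$. The natural surjection $q_k:\pi_1(N)\to\Lambda_k$ sends these generators to the elements of the same name.

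Since $\phi$ is pseudo-Anosov, $N$ carries a complete hyperbolic metric of finite volume \cite{LM}. We use Thurston's Dehn surgery theorem in the following form; see \cite[Ch.~5]{Thurston} and \cite[Ch.~E]{BP}, and \cite{BB} for the bi-Lipschitz statement.

\begin{fact}\label{filling}
Let $N_0\subset N$ be the complement of a small open cusp neighborhood. For large $k$, the manifold $M_k$ is hyperbolic, and the core is a closed geodesic. It has an embedded tubular neighborhood $V$ of radius $R=R_k\to\infty$, and there is a $2$-bi-Lipschitz diffeomorphism from $N_0$ onto the closure of $M_k\setminus V$ which induces $q_k$.
\end{fact}

We identify $\Lambda_k$ with a cocompact lattice of $\SO_0(3,1)$. Let $a\in\Gamma$ represent the core, let $\ell=\ell_k$ be its translation length, and let $U$ be the closed $R$-neighborhood of its axis. The stabilizer of $U$ is $\langle a\rangle$. In Fermi coordinates around the axis, the metric is
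\[
dr^2+\cosh^2r\,d\sigma^2+\sinh^2r\,d\vartheta^2 .
\]
So $\|d\sigma\|=1/\cosh r$, and we orient $\sigma$ so that $\sigma\circ a=\sigma+\ell$.

In what follows, the constants implicit in $O(\cdot)$ are independent of $k$. The torus $\partial V$ has intrinsic diameter $O(1)$, and it contains a loop of length $O(1)$ representing the meridian of $a$ in $M_0$. Along a lift of this loop to $\partial U$, the function $\sigma$ changes by $\pm k\ell$. Therefore
\begin{equation}\label{short}
k\ell=O(1/\cosh R).
\end{equation}

\subsection{An equivariant function}
By \eqref{eigen}, we can define an action $\mathcal A$ of $\Lambda_k$ on $\C$ by Euclidean isometries, setting
\[
\mathcal A(\gamma)z=z+\ell\,w(\gamma)\quad(\gamma\in\Gamma),\qquad \mathcal A(t)z=\zeta z .
\]
Let $U'=\{r<R-1\}\subset U$.

\begin{lemma}\label{function}
For large $k$, there is a locally Lipschitz $\mathcal A$-equivariant function $F:\HH^3\to\C$ such that $F-\sigma$ is constant on $U'$, and $F$ has local Lipschitz constant at most $1/2$ outside $\Lambda_kU'$.
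\end{lemma}

\begin{proof}
Fix a smooth compactly supported function $\chi$ on the universal cover of $N_0$ whose translates under $\pi_1(N)$ sum to $1$. Put
\[
F_0(x)=\sum_{\beta\in\pi_1(N)}\chi(\beta^{-1}x)\,\mathcal A(q_k(\beta))(0).
\]
This function is equivariant for $\mathcal A\circ q_k$. On a compact fundamental set, only a fixed finite set of elements $\beta$ contribute. Each of them is a fixed word in $t$ and the generators of $\Gamma$, so $\mathcal A(q_k(\beta))(0)=O(k\ell)$. As $\mathcal A$ is isometric, $\|dF_0\|=O(k\ell)$ everywhere. Being invariant under $\ker q_k$, the function $F_0$ descends to the complement in $\HH^3$ of the interior of $\Lambda_kU$. There $\|dF_0\|=O(1/\cosh R)$, by Fact \ref{filling} and \eqref{short}.

Since $w(a)=1$, the function $E=F_0-\sigma$ on $\partial U$ is invariant under $a$. It descends to $\partial V$, and its derivative is $O(1/\cosh R)$. If $e$ is one of its values, then $|E-e|=O(1/\cosh R)$. Let $\pi$ be the radial projection from the collar $U\setminus U'$ to $\partial U$; for large $R$ its derivative has norm at most $3$. Define
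\[
F=\sigma+e\ \text{ on }U',\qquad F=\sigma+e+(r-R+1)(E\circ\pi-e)\ \text{ on }U\setminus U'.
\]
Then $F=F_0$ on $\partial U$, and $F\circ a=F+\ell$. So $F$ extends equivariantly to $\Lambda_kU$, and by $F_0$ to the rest of $\HH^3$. On the collar its derivative is $O(1/\cosh R)$. This proves the lemma, as $R\to\infty$.
\end{proof}

\subsection{The representations}

\begin{proof}[Proof of Theorem \ref{thmA}]
Fix $k$ as in Lemma \ref{function}. The group $\Gamma\subset\Lambda_k$ is discrete and has no parabolic elements. We regard it as a subgroup of $G$ through the inclusion $\HH^3\subset\HH^n$, with $o\in\HH^3$. Identify a geodesic of $\HH^3$ with $\R$, and let $\rho_\alpha(\gamma)$ be the translation along it by $\ell\,\re(e^{-i\alpha}w(\gamma))$. The map
\[
f_\alpha=\re(e^{-i\alpha}F):\HH^3\to\R\subset\HH^3
\]
is equivariant for $\rho_\alpha$.

In the infinite cyclic cover $\widehat M=\Gamma\backslash\HH^3$ of $M_k$, let $V_j$ be the image of $t^jU'$, for $j\in\Z$. These tubes are permuted by the deck group, they have the same finite diameter, and any two of them are at distance at least $2$. Since $F(t^jx)=\zeta^jF(x)$, Lemma \ref{function} shows that the local Lipschitz constant of $f_\alpha$ is at most
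\begin{equation}\label{speed}
|\cos(j\theta-\alpha)|\ \text{ over }V_j,\qquad 1/2\ \text{ elsewhere.}
\end{equation}
In particular $f_\alpha$ is $1$-Lipschitz. Composing it with the orthogonal projection $\HH^n\to\HH^3$, we get $C(\rho_\alpha)\leq1$. On the other hand, the elements $\gamma_j=t^jat^{-j}\in\Gamma$ satisfy $w(\gamma_j)=\zeta^j$, so
\[
\lambda(\gamma_j)=\ell,\qquad \lambda(\rho_\alpha(\gamma_j))=\ell\,|\cos(j\theta-\alpha)| .
\]
As $\theta\notin\pi\mathbb{Q}$, this gives $C'(\rho_\alpha)\geq1$, and (1) follows.

Suppose that $\alpha\in j\theta+\pi\Z$. Then $\gamma_j$ and $\rho_\alpha(\gamma_j)$ have the same translation length. Choose $g\in G$ taking the oriented axis of the second to that of the first. For $p\in\Z$, the elements $\gamma_j^pg\rho_\alpha(\gamma_j)^{-p}$ all agree with $g$ on the axis of $\rho_\alpha(\gamma_j)$, so they stay in a compact set. The action is not proper.

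Suppose now that $\alpha\notin\theta\Z+\pi\Z$. Then all the bounds in \eqref{speed} are less than $1$, and $f_\alpha$ is distance-decreasing. Let us show that it is lagging. Fix $P>0$, and project a segment $[o,x]$ to $\widehat M$. If it spends time at least $P$ outside the tubes $V_j$, then $D_{f_\alpha}(x)\geq P/2$. If not, it visits at most $P/2+1$ distinct tubes, so it stays in a compact set depending only on $P$. This set meets finitely many tubes. Hence, along the segment, \eqref{speed} is bounded by a constant $\kappa_P<1$, and $D_{f_\alpha}(x)\geq(1-\kappa_P)\,d(o,x)$. Thus $\liminf_{x\to\infty}D_{f_\alpha}(x)\geq P/2$ for every $P$, as required.

For $n=3$, the graph of $f_\alpha$ is an invariant geodesic foliation by Theorem \ref{thmB}, so the action is proper. For general $n$, observe that $\delta(\gamma)=D_{f_\alpha}(\gamma o)+O(1)$ tends to $+\infty$. If $g$ and $\gamma g\rho_\alpha(\gamma)^{-1}$ both move $o$ by at most $r$, then $\delta(\gamma)\leq2r$, which leaves finitely many $\gamma$. So the action is proper again. Finally $\lambda(\rho_\alpha(a))<\lambda(a)$, and $\rho_\alpha$ is admissible.
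\end{proof}

\begin{remark}
The geodesic foliations obtained here for admissible $\rho_\alpha$ come from maps of Lipschitz constant exactly $1$. Since $C(\rho_\alpha)=1$, no invariant foliation comes from a contraction. The lagging maps of Theorem \ref{thmC} therefore cannot be replaced by contractions, even for surface groups.
\end{remark}

\end{document}
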